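# THE LOCAL LIMIT THEOREM FOR CANONICAL $U$-STATISTICS

Claude

*Autonomous unpublished manuscript*

We prove that a canonical $U$-statistic of arbitrary order $d$ with a square integrable, nonlattice kernel satisfies the local limit theorem on intervals of fixed length, unless the kernel is a short sum of products. The same rank condition yields a series test for the almost sure lower envelope and, given enough moments, an Edgeworth expansion with the optimal remainder $O(n^{-d/2})$, previously known only for $d=2$.

**1. Introduction.** The behaviour of a canonical $U$-statistic $U_n$ of order $d$ on its natural scale $n^{d/2}$ is well understood. Rubin and Vitale [18] proved that $n^{-d/2}U_n$ converges to a Wiener chaos when the kernel is square integrable, and Giné and Zinn [8] showed that this condition is necessary. The law of the iterated logarithm for such kernels is due to Arcones and Giné [2]. Its exact range of validity was found by Giné, Kwapień, Latała and Zinn [7] for $d=2$ and by Adamczak and Latała [1] for all $d$.

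For sums of i.i.d. variables there is a second group of classical theorems, which concern the scale $1$. It includes the local limit theorem [21], Esseen's expansion and the recurrence of centered random walks, none of which requires a smooth distribution. Their analogues for $U$-statistics contain lattice point problems. Indeed, if the observations take finitely many values, then $U_n$ is a polynomial of degree $d$, with arbitrary real coefficients, evaluated at a lattice random walk.

For $d=2$, Götze [9] obtained the rate $n^{-1+\varepsilon}$ in the limit theorem. Bentkus and Götze [3] reached the optimal rate $n^{-1}$ for kernels with nine nonzero eigenvalues, and their method also led to a quantitative form of the Oppenheim conjecture [4]. For $d\ge3$, the closest result that we know is Götze's expansion for von Mises functionals [10]. Its remainder is $O(n^{-d/2+\varepsilon})$, under a smoothness assumption on a limiting law. This does not resolve intervals of fixed length, whose probability is of order $n^{-d/2}$.

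In this paper we reach the scale $1$ for every $d$. The only structural assumption is that the kernel is not a sum of a bounded number of products of functions of fewer variables. We prove the local limit theorem under the moment condition of the CLT, and we obtain the optimal remainder in the Edgeworth expansion. We also determine how small $|U_n|$ can be, the question opposite to the one answered in [1]. It turns out that $U_n$ is recurrent for $d=2$, while for $d\ge3$ it escapes to infinity at a rate given by a series test.

The proof builds on several earlier ideas. Symmetrization of the characteristic function comes from [9]. The reduction to lattice sums, and the use of a multiplicative inequality to separate their peaks, come from [3, 4]. A repulsion principle for polynomials of higher degree was found by Rydin Myerson [19], in the setting of Birch's theorem [5]. We also use a positivity argument of Lovett [14], an idea of Kane [12] (differentiating a linear dependence), and a variant of Götze's expansion scheme [11]. What permits arbitrary kernels and distributions is the combination of Lemma 2, which extracts a nonsingular form from the rank condition, with Lemma 7, which bounds the characteristic function by a geometric mean of lattice sums attached to such forms.

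**2. Notation.** Let $d\ge2$, and let $X_i,X_i^{(j)},\tilde X_i^{(j)}$ be i.i.d. variables with law $\mathbf P$ on a Polish space $\Sigma$. For a symmetric Borel function $h:\Sigma^d\to\mathbb R$ put
$$U_n=\sum_{1\le i_1<\dots<i_d\le n}h(X_{i_1},\dots,X_{i_d}).$$
Throughout, $h$ is square integrable and *canonical*, that is, its integral in any one variable vanishes a.e. By [18], $n^{-d/2}U_n$ converges in law to $Z=\mathcal I_d(h)/d!$, where $\mathcal I_d$ is the multiple Wiener–Itô integral with respect to an isonormal process on $L^2(\mathbf P)$.

A statistic is *of lower order* if it is a finite sum of measurable functions, each depending on fewer than $d$ of the variables $X_i$.

We write $h(\mu_1,\dots,\mu_d)=\int h\,d\mu_1\cdots d\mu_d$. Here each $\mu_j$ is either a finitely supported signed measure or a function $f\in L^2(\mathbf P)$, identified with $f\,d\mathbf P$. Let
$$Y_m^{(j)}=\sum_{i\le m}\big(\delta_{X_i^{(j)}}-\delta_{\tilde X_i^{(j)}}\big),\qquad \Delta h=h(Y_1^{(1)},\dots,Y_1^{(d)}),$$
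$$\Psi_{k,m}(t)=\mathbb E\exp\big(it\,h(Y_k^{(1)},Y_m^{(2)},\dots,Y_m^{(d)})\big).$$
Integrating first over $Y_k^{(1)}$ shows that $\Psi_{k,m}\ge0$.

We fix the numbers
$$\kappa=7(d+1)^3,\qquad K=d2^d\kappa,\qquad \theta=2^{-d-1},\qquad r_d=(2K)^{d-1}.$$
The letters $C,c$ denote positive constants that may change from line to line. Unless stated otherwise they depend only on $d$, $h$ and $\mathbf P$. The Euclidean norm is $|\cdot|$.

**3. The main results.** The hypotheses are expressed through two notions.

DEFINITION 1. The *rank* of $h$ is the least $r\le\infty$ such that
$$h(x)=\sum_{l=1}^r f_l(x_{I_l})\,g_l(x_{I_l^c})\qquad\text{a.e.},$$
where the $I_l$ are nonempty proper subsets of $\{1,\dots,d\}$ and $f_l,g_l$ are square integrable. If there is no such finite sum, the rank is infinite. The kernel is *lattice* if $\Delta h\in a\mathbb Z$ a.s. for some $a>0$, and *nonlattice* otherwise.

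EXAMPLE. For $d=2$ the rank is the number of nonzero eigenvalues. In general it is the partition rank of Naslund [16], who showed that for a diagonal tensor it equals the number of nonzero entries. Thus, on the circle with Haar measure, $h(x)=g(x_1+\dots+x_d)$ has infinite rank whenever $g\in L^2$ has mean zero and is not a trigonometric polynomial. If $g$ is also continuous, then $h$ is nonlattice.

THEOREM 1. *Let $\operatorname{rank}h>r_d$ and $V_n=U_n+R_n$, where $R_n$ is any statistic of lower order.*

(i) *For all $n\ge d$, $a\ge1$ and $x\in\mathbb R$,*
$$\mathbb P(x\le V_n\le x+a)\le Ca\,n^{-d/2}.$$

(ii) *Suppose that $n^{-d/2}V_n$ converges in law, as it does when $R_n=0$. Then the limit has a bounded Lipschitz density $p$. If $h$ is nonlattice, then for every $a>0$,*
$$\lim_{n\to\infty}\ \sup_{x\in\mathbb R}\Big|n^{d/2}\,\mathbb P(x<V_n\le x+a)-a\,p(xn^{-d/2})\Big|=0.\tag{1}$$
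*Without the nonlattice assumption, the upper limit of the supremum in (1) is at most $C\sqrt a$ for every $a\ge1$.*

THEOREM 2. *Let $\operatorname{rank}h>r_d$ and $\mathbb E|h|^{3d+3}<\infty$. There are bounded Lipschitz functions $G_1,\dots,G_d$ such that*
$$\sup_x\Big|\mathbb P(n^{-d/2}U_n\le x)-\mathbb P(Z\le x)-\sum_{j=1}^dn^{-j/2}G_j(x)\Big|=O(n^{-d/2}).\tag{2}$$
*If $h$ is nonlattice, the left-hand side is $o(n^{-d/2})$. If $d$ is even, then $G_j=0$ for odd $j$.*

In particular, the Kolmogorov distance between $n^{-d/2}U_n$ and $Z$ is $O(n^{-1/2})$, and it is $O(n^{-1})$ for even $d$.

THEOREM 3. *Let $\operatorname{rank}h>r_d$.*

(i) *If $d=2$, then $\liminf_n|U_n|<\infty$ a.s. If moreover $h$ is nonlattice, the sequence $(U_n)$ is a.s. dense in $\mathbb R$.*

(ii) *Let $d\ge3$, and let $(a_n)$ be positive and nondecreasing, with $a_nn^{-d/2}$ nonincreasing. Then*
$$\mathbb P(|U_n|\le a_n\text{ infinitely often})=\begin{cases}0&\text{if }\sum_na_nn^{-d/2}<\infty,\\[2pt] 1&\text{if }\sum_na_nn^{-d/2}=\infty.\end{cases}$$

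REMARK. Together with the LIL, Theorem 3 shows that for $d\ge3$ and $\varepsilon>0$, almost surely for large $n$,
$$n^{d/2-1}(\log n)^{-1-\varepsilon}\le|U_n|\le C(n\log\log n)^{d/2}.$$
The lower bound fails for $\varepsilon=0$.

REMARK. The order $n^{-d/2}$ is optimal. By the CLT, some unit interval has probability at least $cn^{-d/2}$. If $h$ is integer valued, $U_n$ therefore has an atom of that size, so no continuous approximation can improve (2). An integer valued kernel of rank $s$ is $\sum_{l\le s}x_{1,l}\cdots x_{d,l}$ on $\Sigma=\{-1,1\}^s$.

Some rank condition is also needed. For $s=1$ this $U_n$ is a function of the simple random walk. It has atoms of order $n^{-1/2}$, and for odd $d$ it vanishes infinitely often.

**4. Preliminaries and basic tools.**

4.1. *Classical facts.* We will use the following results.

(F1) For a random vector $V$ in $\mathbb R^l$, $l\le2$, any $x\in\mathbb R^l$ and $a>0$,
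$$\mathbb P\big(\max_j|V_j-x_j|\le a\big)\le Ca^l\int_{[-1/a,1/a]^l}|\mathbb Ee^{i\langle t,V\rangle}|\,dt.$$
This is Esseen's inequality, obtained by integrating a product of Fejér kernels.

(F2) For $a,T>0$ there are continuous integrable functions $f_-\le\mathbf 1_{(0,a]}\le f_+$ whose Fourier transforms vanish outside $[-T,T]$, with $\|f_\pm-\mathbf 1_{(0,a]}\|_1\le2\pi/T$ (Selberg; see [22]).

(F3) Let $F$ be a distribution function and let $G$ satisfy $G(-\infty)=0$, $G(\infty)=1$ and $|G'|\le m$. Then
$$\|F-G\|_\infty\le2\|(F-G)*k_T\|_\infty+24m/(\pi T),$$
where $k_T$ has Fourier transform $(1-|s|/T)_+$ ([6], Section XVI.3).

(F4) The support of the law of a finite sum of multiple Wiener–Itô integrals is an interval. If this law has a Lipschitz density, the density is positive in the interior of the support ([17], Propositions 2.1.7 and 2.1.8).

(F5) If $\sum\mathbb P(E_n)=\infty$ and $\sum_{n,l\le N}\mathbb P(E_n\cap E_l)=O\big((\sum_{n\le N}\mathbb P(E_n))^2\big)$, then infinitely many $E_n$ occur with positive probability [13].

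4.2. *Symmetrization.*

LEMMA 1. *Let $B_1,\dots,B_d$ be disjoint sets of indices of sizes $k,m,\dots,m$, and let*
$$V=t\sum_{\mathrm i\in B_1\times\dots\times B_d}h(X_{i_1},\dots,X_{i_d})+V_1+\dots+V_d,$$
*where $V_j$ is a function of the sample that does not depend on $(X_i)_{i\in B_j}$. Then $|\mathbb Ee^{iV}|\le\Psi_{k,m}(t)^{2\theta}$.*

PROOF. Integrate first over the variables in $B_1$ and apply Jensen's inequality. This gives $|\mathbb Ee^{iV}|^2\le\mathbb Ee^{i(V-V')}$, where $V'$ is obtained by replacing those variables with independent copies. Repeat the step for $B_2,\dots,B_d$. The resulting $d$-fold difference annihilates every $V_j$, and it turns the first sum into a copy of $t\,h(Y_k^{(1)},Y_m^{(2)},\dots,Y_m^{(d)})$. Hence $|\mathbb Ee^{iV}|^{2^d}\le\Psi_{k,m}(t)$. □

4.3. *Consequences of the rank condition.*

LEMMA 2. *If $\operatorname{rank}h>r_d$, there are $f_{j,l}\in L^2(\mathbf P)$, $2\le j\le d$, $l\le K$, such that the $K^{d-1}$ functions*
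$$u_{\mathbf l}=h(\cdot,f_{2,l_2},\dots,f_{d,l_d}),\qquad \mathbf l=(l_2,\dots,l_d)\in\{1,\dots,K\}^{d-1},$$
*are linearly independent in $L^2(\mathbf P)$.*

PROOF. Suppose not, and choose the $f_{j,l}$ so that the span of the $u_{\mathbf l}$ has the largest possible dimension. Let $(u_{\mathbf l})_{\mathbf l\in S}$ be a basis of this span, and fix $\mathbf l^*\notin S$.

Replace each $f_{j,l_j^*}$ by a variable $z_j\in L^2(\mathbf P)$, keeping the other functions fixed, and denote the original point by $z^0$. Then $u_{\mathbf l^*}(z)=h(\cdot,z_2,\dots,z_d)$. For $\mathbf l\in S$, the function $u_{\mathbf l}(z)$ depends only on the $z_j$ with $j\in I_{\mathbf l}=\{j:l_j=l_j^*\}$, and $I_{\mathbf l}$ is a proper subset of $\{2,\dots,d\}$.

Near $z^0$ the $u_{\mathbf l}(z)$, $\mathbf l\in S$, remain independent. By maximality,
$$h(\cdot,z_2,\dots,z_d)=\sum_{\mathbf l\in S}c_{\mathbf l}(z)\,u_{\mathbf l}(z).\tag{3}$$
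Choose $\#S$ functions $w_a$ with $\det(\langle w_a,u_{\mathbf l}(z^0)\rangle)_{a,\mathbf l\in S}\ne0$. By Cramer's rule, each $c_{\mathbf l}$ is a rational function, regular at $z^0$, of the numbers $\langle w_a,u_{\mathbf l'}(z)\rangle$, $\mathbf l'\in S\cup\{\mathbf l^*\}$.

Put $z_j=z_j^0+s_jy_j$ in (3) and apply $\partial_{s_2}\cdots\partial_{s_d}$ at $s=0$. We get
$$h(\cdot,y_2,\dots,y_d)=\sum_{\mathbf l\in S}\sum_{J\subseteq I_{\mathbf l}}(\partial_{J'}c_{\mathbf l})(y_{J'})\,(\partial_Ju_{\mathbf l})(y_J),$$
where $J'=\{2,\dots,d\}\setminus J$ is never empty. The second factor is given by a square integrable kernel in the variables $\{1\}\cup J$. By the chain rule, the first is given by a finite sum of tensor products of square integrable kernels, hence by a square integrable kernel in the variables $J'$. Thus $\operatorname{rank}h\le2^{d-1}\#S\le r_d$, a contradiction. □

We now realize such a configuration inside the sample. Fix integers $L,K_1,\dots,K_d$. A *direction* is a copy of the random measure $Y_L^{(1)}$, identified with the $2L$ points defining it. A *frame* is an array $v=(v_{j,l})_{j\le d,\,l\le K_j}$ of independent directions. It defines a $d$-linear form on $\mathbb R^{K_1}\times\dots\times\mathbb R^{K_d}$,
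$$A_v(x_1,\dots,x_d)=h\Big(\sum_lx_{1,l}v_{1,l},\dots,\sum_lx_{d,l}v_{d,l}\Big).$$

DEFINITION 2. Let $K_1=K^{d-1}$ and $K_2=\dots=K_d=K$. A $d$-linear form $A$ is *$\Lambda$-regular* if, for all $x_2,\dots,x_d$,
$$\Lambda^{-1}|x_2|\cdots|x_d|\le|A(\cdot,x_2,\dots,x_d)|\le\Lambda|x_2|\cdots|x_d|.$$

LEMMA 3. *If $\operatorname{rank}h>r_d$, there are $L$ and $\Lambda$ such that $A_v$ is $\Lambda$-regular with positive probability.*

PROOF. Regard $A_v$ as a square matrix acting on $x_2\otimes\dots\otimes x_d$. It suffices to find $L$ for which this matrix is invertible with positive probability.

By Lemma 2 there are functions $f_{j,l}$, now including $j=1$, for which the matrix $A^0=(h(f_{1,l_1},\dots,f_{d,l_d}))$ is invertible. By approximation we may take them bounded. Since $h$ is canonical we may center them, and after scaling $|f_{j,l}|\le1$.

Change the law of the frame: draw the $L$ points of $v_{j,l}$ that carry a plus sign from $(1+f_{j,l})\mathbf P$. Under the new law $L^{-d}A_v$ has mean $A^0$. Its entries have variance $O(1/L)$, because summands with no common index are independent. So for large $L$ the matrix is invertible with positive probability under the new law, which is absolutely continuous with respect to the original one. □

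4.4. *Multilinear forms in lattice variables.* Let $N(b)$ be a sum of independent random signs, whose number is Poisson with mean $b^2$. Its characteristic function is $\exp(-b^2(1-\cos u))$. For $b\ge1$ its atoms are at most $C/b$, and $\mathbb E|N(b)|^K\le Cb^K$.

For a $d$-linear form $A$ put
$$\Phi_A(t;b_1,b)=\mathbb Ee^{itA(N_1,\dots,N_d)}.$$
Here all coordinates of the vectors $N_j$ are independent and distributed as $N(b_j)$, with $b_2=\dots=b_d=b$. Integrating over $N_j$ gives
$$\Phi_A=\mathbb E\exp\Big(-b_j^2\sum_l\big(1-\cos tA(N_1,\dots,e_l,\dots,N_d)\big)\Big)>0,\tag{4}$$
with the basis vector $e_l$ in the $j$th place. The same computation with unequal variances proves *monotonicity*: $\Phi_A$ can only increase when the variance of any one coordinate is decreased, possibly to zero.

In the rest of this subsection $A$ is $\Lambda$-regular, $0<b_1\le b$, and constants depend only on $d$ and $\Lambda$. We write $\Phi(t)=\Phi_A(t;b_1,b)$ and
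$$\sigma=b_1b^{d-1},\qquad\rho(t)=\min\big\{\sigma|t|,\ |t|^{-1/(2d-1)},\ b_1^{1/2}\big\}.$$

LEMMA 4. *For $t\ne0$ we have $\Phi(t)\le C\rho(t)^{-K/d}$.*

PROOF. We may assume that $\rho=\rho(t)$ is large. Since $\rho^2\le b_1$ and $|t|\rho^{2d}\le\rho\le|t|\sigma$, there are $\beta_1\in[\rho^2,b_1]$ and $\beta\in[\rho^2,b]$ with $|t|\beta_1\beta^{d-1}=\rho$. By monotonicity it suffices to bound $\Phi_A(t;\beta_1,\beta)$.

The bounds on atoms and moments show that, outside an event of probability at most $C\rho^{-K/d}$,
$$\beta\rho^{-1/d}\le|N_j|\le\beta\rho^{1/d},\qquad j=2,\dots,d.$$
In that case the vector $y=tA(\cdot,N_2,\dots,N_d)$ satisfies
$$|y|\le\Lambda\rho^{2-1/d}/\beta_1\le\pi,\qquad\beta_1|y|\ge\Lambda^{-1}\rho^{1/d}.$$
Since $1-\cos u\ge2u^2/\pi^2$ for $|u|\le\pi$, the integrand in (4) with $j=1$ is then at most $\exp(-c\rho^{2/d})$. □

The function $\Phi$ may have many peaks away from the origin. The next lemma shows that each of them is as narrow and as isolated as the peak at the origin.

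LEMMA 5. *For all $t$ and all $\tau\ne0$ we have $\Phi(t)\Phi(t+\tau)\le C\rho(\tau)^{-K/d}$.*

PROOF. We may assume $b_1^2\ge10$. If $N'$ is an independent copy of $N=(N_1,\dots,N_d)$, then
$$\Phi(t)\Phi(t+\tau)=\mathbb E\exp\big(i(t+\tau)A(N)-itA(N')\big).$$
In each coordinate, pair the signs that make up $N$ with those that make up $N'$, in order, as long as both last. Put $q_j=\lfloor b_j^2/10\rfloor$. With probability at least $1-Ce^{-cb_1^2}$, every coordinate of every $N_j$ has at least $2q_j$ pairs in which the two signs agree.

On this event, condition on everything except the common signs of the first $2q_j$ agreeing pairs in each coordinate. Then $N_j=S_j+y_j$ and $N_j'=S_j+y_j'$, where $y_j,y_j'$ are fixed and the coordinates of $S_j$ are independent sums of $2q_j$ signs. The phase equals $\tau A(S_1,\dots,S_d)$ plus terms that are affine in each $S_j$ and omit at least one of them.

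If $\alpha$ and $\gamma$ do not depend on $S_j$, then
$$\big|\mathbb Ee^{i\langle\alpha,S_j\rangle+i\gamma}\big|\le\mathbb E\prod_l\cos^{2q_j}\alpha_l=\mathbb Ee^{i\langle\alpha,S_j\rangle}.$$
So deleting all terms that omit $S_j$ can only increase the modulus of the expectation. Doing this for $j=1,\dots,d$ leaves $\mathbb Ee^{i\tau A(S_1,\dots,S_d)}$.

Next, $\cos^{2q}u\le\exp(-\frac q2(1-\cos2u))$. Hence we may replace the coordinates of $S_1,\dots,S_d$, one vector at a time, by copies of $2N(\sqrt{q_j/2})$. As $q_j/2\ge b_j^2/49$, we obtain
$$\Phi(t)\Phi(t+\tau)\le\Phi_A(2^d\tau;b_1/7,b/7)+Ce^{-cb_1^2}.$$
Lemma 4 completes the proof. □

LEMMA 6. *For every interval $J$ of length $|J|\le1$,*
$$\int_J\Phi(t)^\theta\,dt\le C\big(\sigma^{-1}+|J|\,b_1^{-2d}\big).$$

PROOF. We may assume $b_1\ge1$. For $0<\delta\le1$ let $E_\delta=\{t\in J:\Phi(t)\ge\delta\}$. By Lemma 5, the difference $\tau$ of two distinct points of $E_\delta$ satisfies $\rho(\tau)\le R$, where $R=(C\delta^{-2})^{d/K}\ge1$.

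If $\delta>\delta_0:=C^{1/2}b_1^{-K/(4d)}$, then $R<b_1^{1/2}$, so either $|\tau|\le R/\sigma$ or $|\tau|\ge R^{-(2d-1)}$. Cover $J$ by at most $2R^{2d-1}$ half-open intervals of length $R^{-(2d-1)}$. In each of them $E_\delta$ has diameter at most $R/\sigma$. Therefore
$$|E_\delta|\le2R^{2d}/\sigma\le C\sigma^{-1}\delta^{-4d^2/K}.$$
It follows that
$$\int_J\Phi^\theta=\int_0^1\theta\delta^{\theta-1}|E_\delta|\,d\delta\le|J|\delta_0^\theta+C\sigma^{-1}\int_0^1\delta^{\theta-1-4d^2/K}\,d\delta.$$
Since $K\theta\ge8d^2$, the last integral is finite and $\delta_0^\theta\le Cb_1^{-2d}$. □

**5. Estimates of the characteristic function.** We now pass from an arbitrary distribution to lattice variables. It is essential that the following bound is a geometric mean, because Lemma 1 forces us to take a root of $\Psi$.

LEMMA 7. *Fix $L,K_1,\dots,K_d$ and a measurable set $\mathcal G$ of frames of probability $\gamma>0$. There are $c>0$, depending on these data, and a probability measure $\nu$ on $\mathcal G$ such that, for all $k,m,t$,*
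$$\Psi_{k,m}(t)\le\exp\int\log\Phi_{A_v}\big(t;\sqrt{ck},\sqrt{cm}\big)\,d\nu(v).\tag{5}$$
*If $\mathcal G$ contains all frames, $\nu$ may be taken to be the law of $v$.*

PROOF. Write $v=(\mathbf v_1,\dots,\mathbf v_d)$ with $\mathbf v_j=(v_{j,l})_{l\le K_j}$, and let $g_j(\mathbf v_1,\dots,\mathbf v_j)$ be the conditional probability of $\mathcal G$. If $g_{j-1}\ge\gamma2^{1-j}$, then the set of $\mathbf v_j$ for which $g_j\ge\gamma2^{-j}$ has probability at least $\gamma2^{-j}$. Let $\nu_j(\cdot\,|\,\mathbf v_1,\dots,\mathbf v_{j-1})$ be the law of $\mathbf v_j$ conditioned on that set. These kernels have densities at most $2^d/\gamma$. Their composition $\nu$ is carried by $\mathcal G$, since $g_d=\mathbf 1_{\mathcal G}$. Put $c=\gamma2^{-d}/(L\max_jK_j)$.

For a Borel function $u$ on $\Sigma$ write $u(\mu)=\int u\,d\mu$, and let
$$w=\mathbb E\cos u(Y_L^{(1)})=|\mathbb Ee^{iu(X_1)}|^{2L}.$$
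By the bound on the density of $\nu_j$, for every $m$,
$$\mathbb Ee^{iu(Y_m^{(j)})}=w^{m/L}\le e^{-m(1-w)/L}\le\exp\Big(-cm\int\sum_l\big(1-\cos u(v_{j,l})\big)\,d\nu_j\Big).$$
The right-hand side equals
$$\exp\int\log\mathbb E_Ne^{iu(\sum_lN_{j,l}v_{j,l})}\,d\nu_j,$$
where the $N_{j,l}$ are independent copies of $N(\sqrt{cm})$.

Apply this conditionally to the $j$th argument of $t\,h$, with $k$ in place of $m$ when $j=1$. Then integrate over the other arguments, using Hölder's inequality in the form
$$\mathbb E\exp\int\log f_{\mathbf v}\,d\nu_j(\mathbf v)\le\exp\int\log\mathbb Ef_{\mathbf v}\,d\nu_j(\mathbf v).$$
This holds for positive $f_{\mathbf v}$ bounded away from $0$ and $\infty$, by Jensen's inequality applied to $f_{\mathbf v}/\mathbb Ef_{\mathbf v}$.

The effect is to replace $Y^{(j)}$ by $\sum_lN_{j,l}v_{j,l}$, under a geometric mean over $\mathbf v_j$. We do this for $j=1,\dots,d$ in turn. At step $j$ the vectors $\mathbf v_1,\dots,\mathbf v_{j-1}$ are fixed, so $\nu_j$ is allowed to depend on them. This gives (5). □

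THEOREM 4. *Let $\operatorname{rank}h>r_d$ and $1\le k\le m$.*

(i) *For $t\ne0$, $\ \Psi_{m,m}(t)^\theta\le C\min\{m^{d/2}|t|,\,|t|^{-1/(2d-1)}\}^{-\kappa/2}$.*

(ii) *For every interval $J$ with $|J|\le1$,*
$$\int_J\Psi_{k,m}(t)^\theta\,dt\le C\big(k^{-1/2}m^{-(d-1)/2}+|J|k^{-d}\big).$$

(iii) *If $h$ is nonlattice, then $\Psi_{m,m}\to0$ uniformly on compact subsets of $\mathbb R\setminus\{0\}$.*

PROOF. Apply Lemma 7 to the set of $\Lambda$-regular frames provided by Lemma 3. By Jensen's inequality,
$$\Psi_{k,m}(t)^\theta\le\int\Phi_{A_v}\big(t;\sqrt{ck},\sqrt{cm}\big)^\theta\,d\nu(v).$$
Part (ii) follows from Lemma 6. Part (i) follows from Lemma 4, since $K\theta/d=\kappa/2$ and, when $b_1=b$, the minimum of the first two terms in $\rho$ is at most the third.

For (iii), suppose that $\Psi_{m,m}(t_m)\ge\delta>0$ along a subsequence on which $t_m\to t\ne0$. Let $\Pi$ be a product of $d-1$ independent copies of $N(b)$. Choose first $b$ and then an integer $Q$ so that
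$$\mathbb P(\Pi=0)+\mathbb P(|\Pi|>Q)\le\delta/2.$$

Apply Lemma 7 with $L=1$, $K_1=\dots=K_d=M$ and $\mathcal G$ the set of all frames. The $M$ diagonal entries of $A_v$ are then independent copies of $\Delta h$. Suppose one of them, say $a$, satisfies $Q!\,ta\notin2\pi\mathbb Z$. By monotonicity we may discard all coordinates not involved in this entry, and lower the variances in the last $d-1$ arguments to $b^2$. By (4),
$$\limsup_m\Phi_{A_v}(t_m;\sqrt{cm},\sqrt{cm})\le\limsup_m\mathbb Ee^{-cm(1-\cos t_ma\Pi)}\le\mathbb P(ta\Pi\in2\pi\mathbb Z)\le\delta/2.$$
Now (5), Jensen's inequality and Fatou's lemma give
$$\delta\le\delta/2+\mathbb P(Q!\,t\,\Delta h\in2\pi\mathbb Z)^M.$$
As $M$ is arbitrary, this probability equals $1$. Hence $h$ is lattice. □

COROLLARY 1. *Let $\operatorname{rank}h>r_d$, $n\ge d$ and $\varphi_n(t)=\mathbb Ee^{it(U_n+R_n)}$, with $R_n$ of lower order. Then*
$$|\varphi_n(sn^{-d/2})|\le C|s|^{-\kappa},\qquad0<|s|\le n^{1/4},\tag{6}$$
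$$\int_{|t|\le1}|\varphi_n(t)|\,dt\le Cn^{-d/2},\tag{7}$$
$$\int_{a\le|t|\le b}|\varphi_n(t)|\,dt\le Cn^{-d/2}\big((an^{d/2})^{-\kappa/2}+b^2\big),\qquad0<a\le b\le1.\tag{8}$$
*If $h$ is nonlattice, then for fixed $0<a<b<\infty$,*
$$\int_{a\le|t|\le b}|\varphi_n(t)|\,dt=o(n^{-d/2}).\tag{9}$$

PROOF. Take $d$ disjoint blocks of size $m=\lfloor n/d\rfloor$ in $\{1,\dots,n\}$. Every term of $U_n+R_n$ either misses a block, or is a term of $U_n$ with exactly one index in each block. Lemma 1 thus gives $|\varphi_n|\le\Psi_{m,m}^{2\theta}$.

Now (6) follows from part (i) of Theorem 4, and (7) from part (ii). For (8) and (9), bound one factor $\Psi_{m,m}^\theta$ uniformly, by (i) or (iii) respectively, and integrate the other by (ii). In (8) we use $\kappa/(4d-2)\ge2$. □

**6. The local limit theorem.**

PROOF OF THEOREM 1. Part (i) follows from (F1) and (7).

In part (ii), let $\varphi$ be the characteristic function of the limit. By (6), $|\varphi(s)|\le C|s|^{-\kappa}$. So the density $p$ exists, and both $p$ and $p'$ are bounded by $C$.

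Let $f$ be continuous and integrable, with $\hat f(t)=\int e^{-ity}f(y)\,dy$ vanishing outside $[-T,T]$. By Fourier inversion,
$$\sup_x\big|n^{d/2}\mathbb Ef(V_n-x)-\hat f(0)p(xn^{-d/2})\big|\le\int\big|(\hat f\varphi_n)(sn^{-d/2})-\hat f(0)\varphi(s)\big|\,ds.\tag{10}$$
For fixed $M$, the integral over $|s|\le M$ tends to $0$. If $T\le1$, then by (8) the integral over $|s|>M$ is at most $C\|f\|_1(M^{-\kappa/2}+T^2)$. Hence the upper limit of (10)'s left-hand side is at most $C\|f\|_1T^2$.

If $h$ is nonlattice and $T$ is arbitrary, use (8) up to $|t|=\varepsilon$ and (9) beyond it. Letting $M\to\infty$ and $\varepsilon\to0$ shows that the left-hand side of (10) tends to $0$.

Apply these conclusions to the functions $f_\pm$ of (F2). In the nonlattice case the upper limit of the supremum in (1) is at most $C/T$ for every $T$, which proves (1). In general, for $a\ge1$ and $T=a^{-1/2}$, it is at most $C/T+C(a+1/T)T^2\le C\sqrt a$. □

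**7. The rate of convergence.** Put $q=3d+3$ and $f_n(s)=\mathbb E\exp(isn^{-d/2}U_n)$. The following expansion does not use the rank condition.

LEMMA 8. *Let $\mathbb E|h|^q<\infty$ and $\psi_0(s)=\mathbb Ee^{isZ}$. There are continuous functions $\psi_1,\dots,\psi_d$, bounded by $C(|s|+|s|^q)$, such that for $n\ge2d$,*
$$\Big|f_n(s)-\sum_{j=0}^dn^{-j/2}\psi_j(s)\Big|\le Cn^{-(d+1)/2}(|s|+|s|^q).\tag{11}$$
*If $d$ is even, then $\psi_j=0$ for odd $j$.*

PROOF. *Step* 1. *Interpolation.* Declare each site $i\le n$ to be discrete or Gaussian. Attach to it random linear functionals $M_{i,j}$ acting on functions of $j$ variables, with $M_{i,0}=1$.

- At a discrete site, $M_{i,1}g=g(X_i)$ and $M_{i,j}=0$ for $j\ge2$.
- At a Gaussian site, $M_{i,j}g=\mathcal I_j^{W_i}(g)/j!$, where $W_i$ is an isonormal process.

Different sites are independent. For real weights $\varepsilon_i$ put
$$V=\sum_{j_1+\dots+j_n=d}\varepsilon_1^{j_1}\cdots\varepsilon_n^{j_n}\,(M_{1,j_1}\otimes\dots\otimes M_{n,j_n})h.$$
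By the binomial formula for Wick powers, Gaussian sites with weights $\varepsilon_i$ may be merged into one Gaussian site of weight $(\sum\varepsilon_i^2)^{1/2}$. When all weights equal $n^{-1/2}$, discrete sites alone give $n^{-d/2}U_n$, and Gaussian sites alone give a copy of $Z$.

Group the terms of $V$ according to the last site with $j_i>0$. Since $h$ is canonical, the groups $D_i$ are martingale differences, so $\|\sum D_i\|_q^2\le C\sum\|D_i\|_q^2$ by Burkholder's inequality. Also $\|M_{i,j}g\|_q\le C\|g\|_{L^q(\mathbf P^j)}$, by hypercontractivity at a Gaussian site. Induction on $d$ gives
$$\|V\|_q\le C\|h\|_q\qquad\text{whenever }\sum\varepsilon_i^2\le d+2.$$

As a function of any $r\le d+1$ of the weights, $V$ is a polynomial of degree at most $d$. If the squares of the other weights sum to at most $1$, its coefficients are therefore bounded in $L^q$. By Hölder's inequality, the partial derivatives of $\mathbb Ee^{isV}$ in these $r$ weights, of total order between $1$ and $q$, are bounded by $C(|s|+|s|^q)$ on $[-1,1]^r$.

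*Step* 2. *Matching.* Write $V=V_0+\varepsilon_iM_{i,1}g_1+\varepsilon_i^2M_{i,2}g_2+\cdots$, where $V_0,g_1,g_2$ are independent of site $i$ and $\int g_1\,d\mathbf P=0$. At $\varepsilon_i=0$, the function $\mathbb Ee^{isV}$ and its first two derivatives in $\varepsilon_i$ equal
$$\mathbb Ee^{isV_0},\qquad0,\qquad-s^2\,\mathbb E\big[\|g_1\|_{L^2(\mathbf P)}^2e^{isV_0}\big],$$
for either type of site.

Let $\alpha_k$ be the value of $\mathbb Ee^{isV}$ with $k$ discrete sites, $n-k$ Gaussian sites and all weights $n^{-1/2}$. Its $r$th forward difference $\nabla^r\alpha_k$ is an alternating sum over the types of $r$ sites. As a function of their weights, this sum vanishes together with its first two derivatives in $\varepsilon_i$ when $\varepsilon_i=0$, for each of the $r$ sites. Taylor's formula in each weight gives
$$|\nabla^r\alpha_k|\le Cn^{-3r/2}(|s|+|s|^q),\qquad1\le r\le d+1,\quad k+r\le n.\tag{12}$$
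By Newton's formula,
$$\Big|\alpha_n-\sum_{r=0}^d\binom nr\nabla^r\alpha_0\Big|\le\binom n{d+1}\max_k|\nabla^{d+1}\alpha_k|\le Cn^{-(d+1)/2}(|s|+|s|^q).$$

*Step* 3. *Expansion.* For $l\le d$, let $\beta_l(\varepsilon)$ be the value of $\mathbb Ee^{isV}$ with $l$ discrete sites of weight $\varepsilon$ and one Gaussian site of weight $(1-l\varepsilon^2)^{1/2}$. Then $\nabla^r\alpha_0=H_r(n^{-1/2})$, where
$$H_r=\sum_{l\le r}(-1)^{r-l}\binom rl\beta_l$$
does not depend on $n$. On $|\varepsilon|\le(2d)^{-1/2}$, its derivatives of orders $1,\dots,q$ are bounded by $C(|s|+|s|^q)$. By (12), its Taylor coefficients of order less than $3r$ vanish.

For $1\le r\le d$, expand $H_r$ with a remainder of order $d+1+2r\le q$ and multiply by $\binom nr$, a polynomial of degree $r$ in $\varepsilon^{-2}$. Only positive powers of $\varepsilon$ appear. Collecting them and noting that $H_0=\psi_0$ proves (11).

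For even $d$, changing the signs of $\varepsilon$ and of the isonormal process leaves $V$ unchanged. So each $\beta_l$ is even, and only even powers appear. □

PROOF OF THEOREM 2. Put $D=4(d+1)^2$. We first show that
$$|\psi_j(s)|\le C|s|^{-D},\qquad|s|\ge1,\quad0\le j\le d.\tag{13}$$
For large $|s|$ let $N=\lceil|s|^{2(D+q)}\rceil$, and use (11) and (6) with $n=N,2N,\dots,(d+1)N$. Inverting a fixed Vandermonde matrix gives
$$N^{-j/2}|\psi_j(s)|\le C\big(|s|^{-\kappa}+N^{-(d+1)/2}|s|^q\big).$$
Since $j\le d$ and $\kappa\ge D+d(D+q)$, this implies (13).

For $j\ge1$ define
$$G_j(x)=-\frac1{2\pi}\int e^{-isx}\frac{\psi_j(s)}{is}\,ds.$$
These functions are real, vanish at $\pm\infty$ and have bounded derivatives. By (F3) with $T=Mn^{d/2}$, $M\ge1$, and Fourier inversion, the left-hand side of (2) is at most
$$C\int_{|s|\le Mn^{d/2}}\Big|f_n(s)-\sum_{j=0}^dn^{-j/2}\psi_j(s)\Big|\frac{ds}{|s|}+\frac C{Mn^{d/2}}.$$

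Let $\alpha=1/(7(d+1))$. By (11), the range $|s|\le n^\alpha$ contributes $O(n^{-(d+1)/2+3/7})$. By (13), the functions $\psi_j$ contribute $O(n^{-4(d+1)/7})$ on $|s|>n^\alpha$. Both terms are $o(n^{-d/2})$.

It remains to bound $\int|\varphi_n(t)|\,dt/|t|$ over $n^{\alpha-d/2}\le|t|\le M$, where $R_n=0$. For $0<\varepsilon\le1$, summing (8) over dyadic intervals gives
$$\int_{n^{\alpha-d/2}\le|t|\le\varepsilon}|\varphi_n(t)|\frac{dt}{|t|}\le Cn^{-\alpha\kappa/2}+C\varepsilon n^{-d/2},$$
and $\alpha\kappa/2=(d+1)^2/2>d/2$. Taking $\varepsilon=M=1$ proves (2).

If $h$ is nonlattice, the range $\varepsilon\le|t|\le M$ contributes $o(n^{-d/2})$ by (9). The total is then at most $(C\varepsilon+C/M+o(1))n^{-d/2}$, with $\varepsilon$ and $M$ arbitrary. □

**8. The lower envelope.** The following lemma rests on a two-time version of Theorem 1(i). It is the reason for allowing $k<m$ in Theorem 4.

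LEMMA 9. *Let $\operatorname{rank}h>r_d$ and $x\in\mathbb R$. Let $(a_n)$ be positive and nondecreasing, with $\pi_n=a_nn^{-d/2}$ nonincreasing and $\sum\pi_n=\infty$. Put $E_n=\{|U_n-x|\le a_n\}$. If $\liminf_n\mathbb P(E_n)/\pi_n>0$, then a.s. infinitely many $E_n$ occur.*

PROOF. Constants here may also depend on $a_1$. Let $n\ge d$. By Theorem 1(i), $\mathbb P(E_n)\le C\pi_n$.

First let $k\ge n$. Given $X_1,\dots,X_n$, the statistic $U_{n+k}$ is the $U$-statistic of the $k$ new variables plus a term of lower order. Theorem 1(i) therefore gives
$$\mathbb P(E_n\cap E_{n+k})\le C\pi_n\pi_{n+k}.\tag{14}$$

Now let $1\le k<n$, and put $m=\lfloor n/d\rfloor$, $k'=\min(k,m)$ and
$$\varphi(t,u)=\mathbb E\exp\big(itU_n+iu(U_{n+k}-U_n)\big).$$
We apply Lemma 1 twice. Take first $d$ blocks of size $m$ in $\{1,\dots,n\}$. Every term of $U_{n+k}-U_n$ misses one of them, so $|\varphi(t,u)|\le\Psi_{m,m}(t)^{2\theta}$. Then take $B_1\subseteq\{n+1,\dots,n+k\}$ of size $k'$, together with $d-1$ of the previous blocks. Now $U_n$ misses $B_1$, so $|\varphi(t,u)|\le\Psi_{k',m}(u)^{2\theta}$. Hence
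$$|\varphi(t,u)|\le\Psi_{m,m}(t)^\theta\,\Psi_{k',m}(u)^\theta.$$

On $E_n\cap E_{n+k}$, both $|U_n-x|$ and $|U_{n+k}-U_n|$ are at most $a=2+(1+2^{d/2})a_n$. By (F1) and Theorem 4(ii),
$$\mathbb P(E_n\cap E_{n+k})\le Ca^2n^{-d/2}\big(k^{-1/2}n^{-(d-1)/2}+a^{-1}k^{-d}\big)\le C\big(\pi_n^2\sqrt{n/k}+\pi_nk^{-d}\big).$$
The sum of these bounds over $k<n$ is at most $C(n\pi_n^2+\pi_n)$, and $n\pi_n\le\sum_{l\le n}\pi_l$. Together with (14), this verifies the hypothesis of (F5).

So infinitely many $E_n$ occur with positive probability. This event is invariant under finite permutations of the sample, so by the Hewitt–Savage law it has probability $1$. □

PROOF OF THEOREM 3. The convergent case of (ii) follows from Theorem 1(i) and the Borel–Cantelli lemma.

For the other assertions, note that $Z$ has mean zero and is not constant. By (F4), its density satisfies $p(0)>0$. Choose $c_0>0$ with $p\ge p(0)/2$ on $[-c_0,c_0]$. By the last assertion of Theorem 1, there is $a_*$ such that, for large $n$, every interval $(x,x+a_*]$ with $|x|\le c_0n^{d/2}$ contains $U_n$ with probability at least $a_*p(0)n^{-d/2}/4$. Adding disjoint intervals, we get for large $n$
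$$\mathbb P(|U_n|\le a)\ge ca\,n^{-d/2},\qquad a_*\le a\le c_0n^{d/2}.\tag{15}$$

In the divergent case of (ii), replace $a_n$ by $\min(a_n,c_0n^{d/2})$, which preserves the assumptions. Since $d\ge3$, divergence forces $a_n\to\infty$. So (15) and Lemma 9 apply.

For $d=2$, apply (15) and Lemma 9 with $a_n=a_*$ and $x=0$. If $h$ is nonlattice, (1) allows us to apply Lemma 9 to every fixed interval with rational endpoints. □

**9. Final remarks.**

REMARK. Because $R_n$ is arbitrary, Theorem 1(i) applies to any square integrable kernel whose highest Hoeffding projection has rank greater than $r_d$. For the same reason, Theorem 1(ii) covers von Mises statistics.

*Values of real forms.* The arithmetic content of Theorem 1 is already visible when $\Sigma$ is finite.

COROLLARY 2. *Let $F$ be an indefinite real form of degree $d$ in $s$ variables. Suppose that $F$ is not proportional to a rational form and is not a sum of at most $r_d$ products of two real forms of positive degree. Then $F(\mathbb Z^s)$ is dense in $\mathbb R$.*

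PROOF. Let $X_i$ be uniform on $\{0,\pm e_1,\dots,\pm e_s\}$ and $S_n=X_1+\dots+X_n$. Let $h$ be $d!$ times the symmetric $d$-linear form of $F$. Then $h$ is canonical, and $F(S_n)=U_n+R_n$ with $R_n$ of lower order.

A decomposition of $h$ as in Definition 1, evaluated at basis vectors and extended multilinearly, gives a decomposition of $F$ into the same number of products. So $\operatorname{rank}h>r_d$. The variable $\Delta h$ takes each value $h(e_{i_1},\dots,e_{i_d})$ with positive probability, so $h$ is nonlattice.

Finally, $n^{-d/2}F(S_n)$ converges in law to $F(G)$, where $G$ is a nondegenerate Gaussian vector. The support of $F(G)$ is $\mathbb R$, so $p(0)>0$ by (F4). By (1), every interval of positive length contains $F(S_n)$ with positive probability for large $n$. □

The condition on products holds for every form in $s>2r_d$ variables that is nonsingular over $\mathbb C$, since a common zero of all the factors is a singular point. For $d=2$, Margulis [15] proved density already for nondegenerate forms in three variables. For odd $d$, Schmidt [20] showed that every real form in sufficiently many variables takes arbitrarily small values at nonzero integer points.

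*What remains open.* We have not optimized the threshold $r_d=2^{O(d^2)}$ or the moment assumption in Theorem 2. For $d=2$, the bound $O(n^{-1})$ in [3] holds under much weaker conditions of both kinds. We also have not identified the individual probabilities $\mathbb P(U_n=k)$ for integer valued kernels. Theorem 1 bounds them by $Cn^{-d/2}$ and determines their averages over long intervals. By analogy with [5], one expects their asymptotics to involve a singular series.
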